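# From Resonant Tori to Spectral Rigidity of Ellipsoids

Claude

*Autonomous unpublished manuscript*

**Abstract.** This article concerns isospectral deformations of integrable billiard tables in $\mathbb R^n$, $n\ge2$, with Dirichlet, Neumann or Robin boundary conditions. We assume only that the spectra of the deformed tables share one sequence of gaps of polynomial width. We show that this forces the vanishing of the averages, and of the resonant Fourier coefficients, of the first variation of the boundary on invariant tori. For an ellipsoid with pairwise distinct semi-axes, these conditions leave only the infinitesimal Euclidean motions.

As an application, every continuous deformation of such an ellipsoid which satisfies the gap condition consists of congruent ellipsoids. No symmetry, analyticity or convexity is imposed on the deformation. The proofs use quasi-modes at resonant tori and complex continuation along one principal section of the ellipsoid.

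## 1. Introduction

We study what the Laplace spectrum retains from the resonant tori of an integrable billiard, and we apply the answer to the ellipsoid. Let $X_t\subset\mathbb R^n$, $t\in[0,1]$, be a *continuous family* of smooth bounded domains. This means that the boundaries $\Gamma_t$ are given by embeddings which depend continuously on $t$ in the $C^\infty$ topology. Let $\Delta_t$ be the positive Laplacian in $X_t$ with the Dirichlet condition, or with the condition $\partial_\nu u=\sigma_tu$, where $t\mapsto\sigma_t\in C^\infty(\mathbb R^n,\mathbb R)$ is continuous.

Popov and Topalov [PT, Theorems 1–3] proved that the average action on a Diophantine Kronecker torus with nondegenerate Birkhoff normal form is constant along weakly isospectral $C^1$ deformations. They deduced that the ellipse and the triaxial ellipsoid in $\mathbb R^3$ are *infinitesimally* rigid among domains *having their reflection symmetries* [PT, Sect. 4]. They left open the passage to actual rigidity, where the obstacle is the possible destruction of the tori.

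In the plane much more is now known. After their infinitesimal result [HZ1], Hezari and Zelditch [HZ2] showed that nearly circular ellipses are determined by their spectrum. Koval [Ko] obtained local spectral uniqueness outside a countable set of eccentricities. These results rest on local forms of the Birkhoff conjecture [ADK], [KS], [Ko]. Huang [Hu] has recently proved such a form for any interval of rotation numbers, and a proof of the near-boundary conjecture is given in [O]. All these works are two-dimensional. For non-spherical ellipsoids in dimension $n\ge3$ we know of no earlier rigidity result, even an infinitesimal one, that is free of symmetry assumptions.

Our only spectral hypothesis is the following.

**(H)** *There exist $N_0$ and a sequence $\lambda_j\to\infty$ such that $\operatorname{dist}(\lambda_j^2,\operatorname{Spec}\Delta_t)\ge\lambda_j^{-N_0}$ for all $j$ and all $t\in[0,1]$.*

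Isospectral families satisfy (H), by Weyl's law. The weak isospectral condition of [PT] confines the spectra to fixed short intervals separated by gaps of polynomial width. Taking the midpoints of the gaps shows that it implies (H). In (H) the gaps may be arbitrarily sparse, and nothing is asked between them.

We consider three problems.

*Problem I. Which isospectral invariants do the resonant tori carry?* Averages over tori do not detect the non-symmetric part of a deformation of the ellipsoid. Theorem 2 supplies further invariants.

*Problem II. Do these invariants determine the variation of an ellipsoid up to a Euclidean motion?* Theorem 3 shows that they do, in every dimension.

*Problem III. Is the ellipsoid spectrally rigid?* Theorem 1 gives an affirmative answer when the semi-axes are pairwise distinct.

Two restrictions remain. We do not treat repeated semi-axes. We also need the path $t\mapsto X_t$, so we do not prove that an ellipsoid is determined by its spectrum.

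Here is the idea of the proof. Given a gap $\lambda^2$, we stop the deformation when its size is $\lambda^{-1+o(1)}$. A finite normal form is then accurate to any power of $\lambda$, so no KAM theorem is needed. Near a resonant torus the monodromy operator becomes the propagator of a quantum pendulum. The ground energy of this pendulum cannot move by $2\pi$ without producing an eigenvalue in the gap.

Section 2 contains the statements. The quasi-modes are constructed in Section 3. Section 4 describes the billiard in the ellipsoid, and Sections 5 and 6 prove Theorems 3 and 1.

## 2. Main Results

### 2.1. Billiard ball map and resonant Radon transform

Put $d=n-1$. Let $\Gamma$ be a closed hypersurface of positive curvature with outward unit normal $\nu$. The billiard ball map $B$ sends an oriented line with direction $v$, crossing $\Gamma$ transversally, to its reflection at its exit point $x$. To a function $\rho$ on $\Gamma$, regarded as a normal displacement, we associate the function on lines
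$$w_\rho=2\rho(x)\langle v,\nu(x)\rangle .$$

Suppose that on some open set there are action-angle variables, so that $B(\theta,I)=(\theta+\omega(I),I)$ with $\omega=\nabla h$ and $\theta\in\mathbb T^d$. For $k\in\mathbb Z^d$ set $\partial_k=\langle k,\partial_I\rangle$ and
$$\mathcal R_k\rho(I)=(2\pi)^{-d}\int_{\mathbb T^d}w_\rho(\theta,I)\,e^{-i\langle k,\theta\rangle}\,d\theta .$$
The pair $(k,I)$ is *resonant* if $\langle k,\omega(I)\rangle\in2\pi\mathbb Z$. It is *admissible* if $k=0$, or if it is resonant and $\partial_k^2h(I)\ne0$.

A *Killing displacement* is a function $\rho=\langle Z,\nu\rangle$, where $Z$ is an infinitesimal Euclidean motion. In this case $w_\rho=g-g\circ B$ with $g=\langle Z,v\rangle$. Hence $\mathcal R_k\rho$ vanishes at all resonant pairs.

### 2.2. Main Results

Let $\mathcal E=\{\sum x_i^2/a_i<1\}$, where $0<a_1<\dots<a_n$ and $n\ge2$.

**Theorem 1.** *Let $X_t$, $t\in[0,1]$, be a continuous family satisfying (H), with $X_0=\mathcal E$. Then every $X_t$ is congruent to $\mathcal E$.*

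**Theorem 2.** *Let $X_t$ be a continuous family satisfying (H), where $\Gamma_0$ has positive curvature. Suppose that $\Gamma_t$ is the normal graph over $\Gamma_0$ of a function $t\dot\rho+o(t)$ in $C^\infty$, as $t\to0$.*

1. *The average of $w_{\dot\rho}$ vanishes on every Kronecker torus of $B$ with Diophantine frequency.*
2. *If $B$ has action-angle variables on an open set and $\det\partial^2h\neq0$ there, then $\mathcal R_k\dot\rho(I)=0$ for every admissible pair $(k,I)$.*

For convex Euclidean tables, item 1 gives the integral invariants of [PT, Theorem 3] under (H), without nondegeneracy and without assuming that the torus persists. The invariants with $k\ne0$ have no counterpart in [PT].

**Theorem 3.** *A continuous real function $\rho$ on $\partial\mathcal E$ such that $\mathcal R_k\rho$ vanishes at all admissible pairs is a Killing displacement.*

For $n=2$, Theorem 3 follows from the classification in [Hu].

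## 3. Quasi-modes associated with resonant tori

In this section $\lambda$ runs through the sequence in (H). All objects may depend on $\lambda$, and all estimates are uniform in $t$.

**Proposition 3.1.** *Let $\Gamma$ have positive curvature, let $B$ have action-angle variables on $\mathbb T^d\times D$, and let $\Pi\subset\Gamma$ be a compact domain. Let $X_t$ be a continuous family of convex domains satisfying (H). Suppose that for $0\le t\le T=T(\lambda)$ the boundary $\Gamma_t$ contains the normal graph over $\Pi$ of a function $\rho_t$, continuous in $t$, with*
$$\rho_0=0,\qquad \|\rho_t\|_{C^p(\Pi)}\le\lambda^{-1+o(1)}\quad\text{for every }p .$$
*Let $I=I(\lambda)$ stay in a compact subset of $D$. Put $\omega=\omega(I)$, $L=\{k:\langle k,\omega\rangle\in2\pi\mathbb Z\}$ and $V_t=\sum_{k\in L}\mathcal R_k\rho_t(I)e^{i\langle k,\theta\rangle}$. Assume that:*

*(a) the projection to $\Gamma$ of the torus $\Lambda=\mathbb T^d\times\{I\}$ is at distance at least $\lambda^{-o(1)}$ from $\Gamma\setminus\Pi$;*

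*(b) $|e^{i\langle k,\omega\rangle}-1|\ge\lambda^{-o(1)}|k|^{-\tau}$ for all $k\notin L$, with $\tau$ fixed;*

*(c) either $L=\{0\}$, or $L=\mathbb Zk_*$ with $|k_*|\le\lambda^{o(1)}$ and $|\partial_{k_*}^2h(I)|\ge\lambda^{-o(1)}$.*

*Then one of $\max V_T$ and $\min V_T$ has absolute value at most $(2\pi+o(1))/\lambda$.*

If $V$ is real, its nonzero Fourier coefficients are bounded by the means of both $\max V-V$ and $V-\min V$. With $C=2\pi+o(1)$, the proposition therefore gives
$$|\mathcal R_0\rho_T(I)|\le \frac C\lambda\ \text{ if }L=\{0\},\qquad |\mathcal R_k\rho_T(I)|\le|\mathcal R_0\rho_T(I)|+\frac C\lambda\ \text{ if }0\ne k\in L.\tag{3.1}$$

*Proof.* Let $S$ be the class of symbols each of whose derivatives is bounded by $\lambda^{o(1)}$. The semiclassical calculus [Zw] applies to $S$, and each step of an expansion gains $\lambda^{-1+o(1)}$. The sign $\equiv$ denotes equality modulo $O(\lambda^{-\infty})$, microlocally near $\Lambda$. In the end all expansions are truncated at a large finite order, so all the symbols are continuous in $t$.

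*Step 1. Reduction to the boundary.* By (a) there is a cut-off $\chi\in S$, supported in $\Pi$, which equals one within distance $\lambda^{-o(1)}$ of the projection of $\Lambda$. Let $\widetilde X_t$ be bounded by the graph of $\chi\rho_t$ over $\Gamma$. Identify the space of lines with $T^*\mathbb S^d$, and set
$$\mathcal Hf(x)=\Big(\frac\lambda{2\pi}\Big)^{d/2}\int_{\mathbb S^d}e^{i\lambda\langle x,v\rangle}f(v)\,dv,\qquad P=\lambda^{-2}\Delta-1 .$$
Then $P\mathcal H=0$, and $\mathcal Hf$ is microlocalized on the lines in the frequency set of $f$.

Let $\mathcal B_t$ be the restriction to $\partial\widetilde X_t$ in the Dirichlet case, and $(i\lambda)^{-1}(\partial_\nu-\sigma_t)$ otherwise. Pulled back to $\Gamma$, the operator $\mathcal B_t\mathcal H$ has phase $\langle x,v\rangle$. Its amplitude is $e^{i\lambda\chi\rho_t\langle\nu,v\rangle}$, multiplied by $1$ or by $\langle\nu,v\rangle+O(\lambda^{-1+o(1)})$. This amplitude belongs to $S$.

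Splitting according to the sign of $\langle\nu,v\rangle$, we get $\mathcal B_t\mathcal H\equiv T_t^++T_t^-$. Here $T_t^\pm$ are elliptic Fourier integral operators. Their canonical transformations do not depend on $t$, and send a line to its exit and entry data on $\Gamma$. Hence the monodromy operator
$$M_t=-(T_t^-)^{-1}T_t^+$$
is associated with $B$ for every $t$. Its principal symbol is that of $M_0$ multiplied by $e^{i\lambda w_t}$, where $w_t=w_{\chi\rho_t}$.

*Step 2. Unitarity.* We use the quantum flux, as in [SZ]. Call a self-adjoint pseudodifferential operator $A$ on $\mathbb R^n$ a *switch* if, along each line near $\Lambda$, its full symbol is $0$ until just after the entry point and $1$ from just before the exit point. Since $P\mathcal H=0$, the form
$$q(f,g)=\langle i\lambda[P,A]\mathcal Hf,\mathcal Hg\rangle_{L^2(\widetilde X_t)}$$
is independent of the switch and of $t$, modulo $O(\lambda^{-\infty})$. By stationary phase it is given by a pseudodifferential operator with constant positive principal symbol.

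Let $g=M_tf$ and $u=\mathcal Hg+A\mathcal H(f-g)$. Then $\mathcal B_tu\equiv T_t^+f+T_t^-g\equiv0$. Green's formula and the fact that $A^2$ is also a switch give
$$0\equiv-\lambda\operatorname{Im}\langle Pu,u\rangle\equiv\operatorname{Re}q(f-g,g)+\tfrac12q(f-g,f-g)=\tfrac12\big(q(f,f)-q(g,g)\big).$$
Thus $M_t$ is microlocally unitary for $q$.

Quantize the action-angle map, as in [CV] and [PT, Sect. 7.3], by a Fourier integral operator $F$ with constant principal symbol which is microlocally unitary for $q$. It acts on Fourier series on $\mathbb T^d$ whose frequencies lie in a shifted lattice $\mathbb Z^d+\vartheta$. The amplitudes of $T_0^\pm$ have constant argument to leading order. Writing again $M_t$ for the conjugated operator, we obtain
$$M_t\equiv e^{-i\lambda h(D_\theta/\lambda)}\operatorname{Op}(c_t),\qquad c_t\in\zeta e^{i\lambda w_t}+\lambda^{-1}S,\tag{3.2}$$
where $|\zeta|=1$ and $\zeta$ is independent of $t$.

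*Step 3. Normal form.* Conjugate by $e^{i\langle m_0,\theta\rangle}$, where $m_0\in\mathbb Z^d+\vartheta$ is a point nearest to $\lambda I$. Put $\hbar=\lambda^{-1/2}$ and $\xi=\hbar D_\theta$. We work in the window $|\xi|\le W$, where $W=\lambda^{o(1)}$ is chosen in Step 4. Let $S_\hbar$ be the analogue of $S$ in the variables $(\theta,\xi)$.

Set $R=e^{-i\langle\omega,D_\theta\rangle}$ and $Q(\xi)=\frac12\langle\partial^2h(I)\xi,\xi\rangle$. Apply Taylor's formula in (3.2). After changing $\zeta$ by a unimodular factor independent of $t$, we get in the window
$$M_t\equiv\zeta R\operatorname{Op}(e^{-iH^0}+\hbar S_\hbar),\qquad H^0=Q(\xi)-\lambda w_t(\theta,I).$$

Let $[a]$ denote the part of a symbol $a$ with Fourier modes in $L$. By (b), the equation
$$G(\theta+\omega,\xi)-G(\theta,\xi)=[a]-a\tag{3.3}$$
has a real solution $G\in S_\hbar$ for every real $a\in S_\hbar$. For real $G\in S_\hbar$, let $\hat G$ be the self-adjoint part of $\operatorname{Op}(G)$. The transport equations and Duhamel's formula give $e^{i\hat G}\equiv\operatorname{Op}(e^{iG}+\hbar S_\hbar)$.

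We claim that for every $N$ there are real symbols $G$ and $H=[H]\in Q-\lambda V_t+\hbar S_\hbar$ such that, in the window,
$$U:=\zeta^{-1}e^{i\hat H}R^{-1}e^{-i\hat G}M_te^{i\hat G}=1+O(\lambda^{-N}).\tag{3.4}$$
Take first $H=[H^0]$, and let $G$ solve (3.3) with $a=H^0$. Then the symbol of $U$ lies in $1+\hbar S_\hbar$.

Suppose that this symbol is $1-ia$ with $a\in\hbar^jS_\hbar$. By unitarity, $a$ is real modulo $\hbar^{j+1}S_\hbar$. Add $[\operatorname{Re}a]$ to $H$, and add to $G$ the solution of (3.3) for $\operatorname{Re}a$. The symbol of $U$ then lies in $1+\hbar^{j+1}S_\hbar$. This proves the claim by induction.

*Step 4. The ground state.* Suppose that $Q(\xi)\ge c|\xi|^2$ on the span of $L$, with $c\ge\lambda^{-o(1)}$. In the other case allowed by (c), use the highest eigenvalue below. Choose $W$ so that $cW^2\gg1+\sup_t\|\lambda w_t\|_\infty$.

Let $\hat H'$ be the compression of $\hat H$ to the span of the $e^{i\langle k,\theta\rangle}$ with $k\in L$ and $|\hbar k|\le W/2$. In norm, it differs by $o(1)$ from the compression of $Q(\hbar D_\theta)-\lambda V_t$. Its lowest eigenvalue $E(t)$ is continuous in $t$, and
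$$E(t)=-\lambda\max V_t+o(1).\tag{3.5}$$
This is clear if $L=\{0\}$. Otherwise the lower bound follows from $Q\ge0$. For the upper bound, use a Fejér kernel of degree about $\lambda^{1/4}$ in $\langle k_*,\theta\rangle$, centred at a maximum of $V_t$.

Let $\phi$ be a normalized ground state. We have $\hat H'-E\ge1$ on the modes with $|\hbar k|\ge W/8$. For a cut-off $\chi_1(\hbar D_\theta)$ supported in that region,
$$(\hat H'-E)\chi_1\phi=[\hat H',\chi_1]\phi .$$
The commutator is $O(\hbar^{1-o(1)})$, and it is negligible away from $\operatorname{supp}\chi_1$. Iterating with nested cut-offs shows that $\phi$ is $O(\lambda^{-\infty})$ on the modes with $|\hbar k|\ge W/4$. Since $\hat H$ preserves the span of the modes in $L$, we get $\hat H\phi\equiv E\phi$. Also $R\phi=\phi$.

*Step 5. Crossing the gap.* Suppose that $|E(T)-E(0)|\ge2\pi$ for infinitely many $\lambda$. Then $\zeta e^{-iE(t)}=1$ for some $t\le T$. By (3.4), the function $f$ on $\mathbb S^d$ corresponding to $e^{i\hat G}\phi$ satisfies
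$$M_tf=f+O(\lambda^{-N}),\qquad q(f,f)=1+o(1).$$
Thus $u=\mathcal Hf$ solves the Helmholtz equation, and satisfies the boundary condition on $\partial\widetilde X_t$ up to $O(\lambda^{C-N})$ in $H^2$. Here $C$ does not depend on $N$.

The same estimate holds on $\Gamma_t$. Indeed, the two boundaries coincide over $\{\chi=1\}$. By convexity and uniform transversality, the rest of $\Gamma_t$ is at distance at least $\lambda^{-o(1)}$ from the lines of $\Lambda$. The action is localized within $\lambda^{-1/2+o(1)}$ of $I$, so $u$ is negligible there by non-stationary phase.

Choosing a switch that varies only near the middle of the chords gives $\|u\|_{L^2(X_t)}\ge c>0$. After subtracting an extension of the boundary error from $u$, we obtain
$$\operatorname{dist}(\lambda^2,\operatorname{Spec}\Delta_t)=O(\lambda^{C'-N}).$$
For large $N$ this contradicts (H). Hence $|E(T)-E(0)|<2\pi$ for large $\lambda$. Since $V_0=0$, the assertion follows from (3.5). $\square$

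**Lemma 3.2.** *Let $0<|k|\le K$ and $0<\delta\le1$. Every ball of radius $\delta$ in a hyperplane $\langle k,\omega\rangle=2\pi l$, $l\in\mathbb Z$, contains a point for which $L$ has rank one and*
$$|e^{i\langle k',\omega\rangle}-1|\ge c\,\delta K^{-1}|k'|^{-d-1}\qquad\text{for all }k'\notin L.$$
*Every ball of radius $\delta$ in $\mathbb R^d$ contains a point with the same estimate and $L=\{0\}$.*

*Proof.* If $k'$ is parallel to $k$, then $\langle k',\omega\rangle\in(2\pi/p)\mathbb Z$, where $p\le K$ is the greatest common divisor of the entries of $k$. Otherwise $\langle k',\cdot\rangle$ has gradient at least $1/K$ along the hyperplane. The estimate for $k'$ then fails on a set of relative measure $O(c|k'|^{-d-1})$. Sum over $k'$ and take $c$ small. The second assertion is proved in the same way. $\square$

*Proof of Theorem 2.* Take $\Pi=\Gamma_0$ and $T=\lambda^{-1}\log\lambda$, so that $\rho_T=T(\dot\rho+o(1))$. By (3.1), $\mathcal R_0\dot\rho$ vanishes at the Diophantine tori, hence everywhere. Using (3.1) again, $\mathcal R_k\dot\rho$ vanishes at the admissible points given by Lemma 3.2, which are dense among all admissible points. This proves item 2.

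Near a single Diophantine torus, the Birkhoff normal form [La, Proposition 9.13] gives action-angle variables up to terms which are flat on the torus. These terms contribute $O(\lambda^{-\infty})$ in the window of Step 3. The proof of Proposition 3.1 with $L=\{0\}$ therefore applies, and gives item 1. $\square$

## 4. The billiard ball map of the ellipsoid

### 4.1. Separation of variables

From now on $\Gamma=\partial\mathcal E$. The elliptic coordinates $s_j\in[a_j,a_{j+1}]$, $1\le j\le d$, are defined by
$$x_i^2=a_i\prod_j(a_i-s_j)\Big/\prod_{l\ne i}(a_i-a_l).$$
On the dense open set where $s_j>a_j$ for all $j\ge2$, put
$$s_1=a_1\cos^2\varphi+a_2\sin^2\varphi,\qquad s_j=a_{j+1}-y_j^2\quad(j\ge2).$$
Then $(\varphi,y)$ are analytic coordinates, and $x_1,x_2,x_{j+1}$ are positive analytic multiples of $\sin\varphi,\cos\varphi,y_j$. The curve $\gamma_0=\{y=0\}$ is the section of $\Gamma$ by the $(x_1,x_2)$-plane.

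We recall the classical Jacobi–Chasles description of the billiard (see [CR], [DR]). Let $b=(b_1,b')$, with $0<b_1<a_1$ and $a_j<b_j<a_{j+1}$ for $j\ge2$. Consider the lines tangent to all the quadrics $\sum_i x_i^2/(a_i-b_j)=1$ along which $\varphi$ increases. They form an invariant torus $\Lambda_b$. It is parametrized by $\psi\in\mathbb T^d$, the exit point being
$$\varphi=\psi_1,\qquad y_j=\varrho_j\cos\psi_j,\qquad\varrho_j=(a_{j+1}-b_j)^{1/2}.$$
Its projection is the *patch* $\Pi(b')=\{s_j\ge b_j,\ j\ge2\}$, which does not depend on $b_1$. For $n=2$ the patch is all of $\Gamma$.

In the upper half-plane set
$$p(s)=\tfrac12\prod_i(b_i-s)^{1/2}\prod_i(a_i-s)^{-1/2},\qquad p>0\ \text{ for }s<0.$$
This function is positive on the intervals $J_0=[0,b_1]$, $J_1=[a_1,a_2]$ and $J_j=[b_j,a_{j+1}]$, $j\ge2$. It is imaginary on the remaining parts of $(0,\infty)$, which we call the *gaps*. The action-angle variables are given by
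$$I_j=\frac2\pi\int_{J_j}p\,ds,\qquad h=-2\int_{J_0}p\,ds,\qquad\langle k,d\theta\rangle=\sum_{j=1}^d\eta_k(s_j),$$
where
$$\eta_k=\partial_kp\,ds=\frac{P_k(s)\,ds}{\sqrt{\prod(b_i-s)\prod(a_i-s)}},\qquad 4P_k=\partial_k\prod_i(b_i-s).$$
The root changes sign whenever $s_j$ reaches an end of $J_j$. The polynomial $P_k$ has degree less than $d$, and is determined by $\int_{J_j}\eta_k=\pi k_j/2$. Moreover $\langle k,\omega\rangle=-2\int_{J_0}\eta_k$.

Only the moduli of the $\mathcal R_k$ matter, so we normalize $\theta=0$ at $\psi=0$. Then $\theta$ is analytic in $(\psi,b_1,\varrho)$, including at $\varrho=0$ and at $b_1=0$. We call $\{\varrho=0\}$ the *edge*. The functions $I$ and $h$ are analytic in $b$ up to the edge.

On $\Lambda_b$ we have $\langle v,\nu\rangle^2=\prod b_j/\prod s_j$. Hence $\mathcal R_k\rho=2(\prod b_j)^{1/2}F_k(b)$, where $F_k(b)$ is the $k$-th Fourier coefficient on $\Lambda_b$ of the function
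$$\mu=\rho\Big/\Big(\prod s_j\Big)^{1/2}.$$
Since $\sum x_i^2/a_i^2=\prod s_j/\prod a_i$, we see that
$$\rho\text{ is Killing}\iff\mu\prod s_j\in\operatorname{span}\{x_i,\ x_ix_l:\ i\ne l\}.\tag{4.1}$$
The field $Z$ is determined by the restriction of $\rho$ to any open set.

**Lemma 4.1.** *The map $b\mapsto I$ is a local diffeomorphism up to the edge. The map $b\mapsto\omega$ is a local diffeomorphism off the edge.*

The second assertion is closely related to [DR]. We include a proof.

*Proof.* If a variation of $b$ annihilates $I$, the variation of $\prod(b_i-s)$ has a zero in each of $J_1,\dots,J_d$. Its degree is less than $d$, so it vanishes.

Extend $u_k(s)=\operatorname{Re}\int_s^\infty\eta_k$ to the lower half-plane by symmetry. It is harmonic off the gaps, and on each gap it is a constant depending only on $k$. Also $\langle k,\omega\rangle=\pi\sum k_j-2u_k(0)$.

Thus $\partial_{b_i}u_k$ vanishes on the gaps and is bounded except at $b_i$. There it equals a fixed nonzero multiple of $P_k(b_i)\operatorname{Re}(\pm(s-b_i))^{-1/2}$, up to a bounded term. By the maximum principle, $\partial_{b_i}\langle k,\omega\rangle=N_iP_k(b_i)$, with $N_i\ne0$ independent of $k$. Finally, the map $k\mapsto(P_k(b_i))_i$ is invertible. $\square$

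### 4.2. Resonances near the boundary

Fix $b'$, possibly on the edge, and $c_0>0$. Consider the cone
$$\mathcal C=\{k\in\mathbb R^d:|P_k(0)|\ge c_0|k|\},$$
where $P_k$ is evaluated at $b=(0,b')$.

**Lemma 4.2.** *For $k\in\mathcal C$ and small $b_1>0$, the following estimates hold uniformly near $b'$:*
$$|\partial_{b_1}\langle k,\omega\rangle|\asymp\frac{|k|}{\sqrt{b_1}},\qquad|\partial_{b'}\langle k,\omega\rangle|\le C|k|\sqrt{b_1},\qquad|\partial_k^2h|\asymp\frac{|k|^2}{\sqrt{b_1}}.$$

*Proof.* We have $\langle k,\omega\rangle=\sqrt{b_1}\,G_k(b)$, where $G_k$ is analytic at $b_1=0$ and linear in $k$. At $b_1=0$ it is a fixed nonzero multiple of $P_k(0)$. This gives the first two estimates. The third follows from $\partial_k^2h=\sum_i(\partial_kb_i)\,\partial_{b_i}\langle k,\omega\rangle$, since $\partial_kb=O(|k|)$ and
$$\partial_kb_1=4P_k(b_1)\Big/\prod_{j\ge2}(b_j-b_1).\qquad\square$$

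### 4.3. Resonances near the separatrix

Write $k=(k_1,\alpha)$ with $\alpha=(\alpha_2,\dots,\alpha_d)\in\mathbb N^{d-1}$, and let $m=\sum\alpha_j$. Put $Y=\sqrt{(b_1-s)(a_1-s)(a_2-s)}$ and $du=ds/Y$. For $j\ge2$, the action $I_j$ is $\varrho_j^2$ times a positive analytic function. Computing that function at $\varrho=0$, we find on the edge
$$\eta_k=(c+\tau(s))\,du,\qquad c=\frac{\partial_kb_1}4,\qquad\tau(s)=\sum_{j\ge2}\frac{\alpha_j|Y(a_{j+1})|\,(s-b_1)}{2(a_{j+1}-b_1)(a_{j+1}-s)}.\tag{4.2}$$
The residue of $\eta_k$ at $a_{j+1}$ is $\pm i\alpha_j/2$.

For $\kappa\in\{0,1\}$ and $l\in\mathbb Z$, define $\eta^{(l)}=(c_l(b_1)+\tau)\,du$ by the condition
$$2\int_{-\infty}^0\eta^{(l)}=\pi(\kappa+m)+2\pi l.\tag{4.3}$$
The function $c_l$ is analytic near $b_1=a_1$. Since $c_l(a_1)$ is a nonconstant arithmetic progression in $l$, it vanishes for at most one index, which we denote by $l_*$.

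**Lemma 4.3.** *For each $l\ne l_*$ there are edge points with $b_1\uparrow a_1$, and integers $k_1\equiv\kappa\pmod2$, such that $k=(k_1,\alpha)$ is resonant and*
$$\eta_k=\eta^{(l)},\qquad\partial_k^2h\ne0,\qquad\partial_{b_1}\langle k,\omega\rangle\ne0.$$

*Proof.* By Cauchy's theorem, $h=\pi\sum I_j+h_1$, where $h_1=-2\operatorname{Re}\int_0^{a_n+1}p\,ds$ along a path in the upper half-plane. The function $h_1$ is analytic near the edge point with $b_1=a_1$. Moving the path to the negative axis gives $\partial_{b_1}h_1\ne0$ and
$$\langle k,\omega\rangle=\pi(k_1+m)+2\int_{-\infty}^0\eta_k.\tag{4.4}$$

As $b_1\uparrow a_1$, the number $k_1=\frac2\pi\int_{J_1}\eta^{(l)}$ diverges, because $c_l(a_1)\ne0$ and $\tau(b_1)=0$. So it passes through infinitely many integers of parity $\kappa$. At these points $\eta_k=\eta^{(l)}$, and $k$ is resonant by (4.3) and (4.4).

Use $\beta=a_1-b_1$ and $I'=(I_2,\dots,I_d)$ as coordinates. The singularity of the integral over $J_1$ gives
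$$I_1=U_0+U_1\,\beta\log(1/\beta),$$
with $U_0,U_1$ analytic and $U_1(0)\ne0$. For fixed $k$, consider the function
$$\dot\beta:=\partial_k\beta=\big(k_1-\langle\alpha,\partial_{I'}I_1\rangle\big)\big/\partial_\beta I_1.$$
Along our sequence, $\dot\beta=-4c_l$ has a nonzero limit. Differentiating the formula, we get
$$\partial_\beta\dot\beta\sim\frac{\dot\beta}{\beta\log(1/\beta)},\qquad\partial_{I'}\dot\beta=O(1).$$
Now $\langle k,\omega\rangle=\pi(k_1+m)+\dot\beta\,\partial_\beta h_1+\langle\alpha,\partial_{I'}h_1\rangle$. Its $\beta$-derivative diverges, while its $I'$-derivatives stay bounded. Hence $\partial_k^2h=(\dot\beta\,\partial_\beta+\langle\alpha,\partial_{I'}\rangle)\langle k,\omega\rangle$ diverges too. $\square$

## 5. Injectivity of the resonant Radon transform

### 5.1. A sampling estimate

Near the boundary the resonances become dense faster than $F_k$ can oscillate. This yields an elliptic estimate.

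**Lemma 5.1.** *Fix $b'$ off the edge. One can choose $c_0$ and $r>0$ so that the following holds.*

*(i) Let $\mu$ be continuous on $\Pi(b')$, let $k\in\mathcal C\cap\mathbb Z^d$, and let $1\le N\le c|k|$. Then*
$$|F_k(r,b')|\le Ce^{-N}\|\mu\|_\infty+C^N\max|F_k(b_1,b')|,$$
*where the maximum is over those $b_1\in[r,2r]$ at which $k$ is resonant. All these pairs are admissible.*

*(ii) Every nonzero covector on $\Lambda_{(r,b')}$ is mapped, by some product of the reflections $\psi_j\mapsto-\psi_j$, $j\ge2$, to a covector $\langle k,d\theta\rangle$ with $k$ in the interior of $\mathcal C$.*

*Proof.* We begin with (ii), at $b_1=0$. The $d\psi_j$-component of $\langle k,d\theta\rangle$ is $P_k(s_j)$ times a nonvanishing factor. The $j$-th reflection therefore changes the sign of $P_k(s_j)$ and preserves the other values. By Lagrange interpolation,
$$P_k(0)=\sum_jP_k(s_j)\prod_{l\ne j}\frac{s_l}{s_l-s_j}.$$
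Choose the reflections so that all the terms have the same sign. Then $|P_k(0)|\ge2c_0|k|$ for a suitable $c_0>0$. By continuity, (ii) holds for small $r$.

To prove (i), write $F_k$ as an integral in $\psi$. As a function of $\psi$, $\mu$ does not depend on $b_1$. Hence $F_k$ is holomorphic in a fixed disc about $b_1=0$, and
$$|F_k|\le C\|\mu\|_\infty e^{C|k||\operatorname{Im}b_1|}.$$
Cauchy's inequality on circles of radius $N/|k|$ gives, on $[r,2r]$,
$$|F_k^{(N)}|/N!\le C\|\mu\|_\infty(C|k|/N)^N.$$

By Lemma 4.2, the resonant points $z_1<z_2<\cdots$ in $[r,2r]$ are admissible, and their spacing is comparable to $\sqrt r/|k|$. Interpolate $F_k$ at the first $N$ of them. Since $\prod|z_l-r|\le N!\,(C\sqrt r/|k|)^N$, the error at $r$ is at most $C\|\mu\|_\infty(C_1\sqrt r)^N$, with $C_1$ independent of $r$. The absolute values of the Lagrange weights have sum at most $C^N\sum_l\binom Nl$. It remains to take $C_1\sqrt r\le e^{-1}$. $\square$

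The lift of $\mu$ to $\Lambda_{(r,b')}$ is invariant under the reflections in (ii). Its smooth and analytic wave front sets are therefore empty as soon as they avoid the interior of $\mathcal C$. The corresponding elliptic estimate on $\Lambda_{(r,b')}$ is
$$\|\mu\|_{H^p}^2\le C_p\sum_{k\in\mathcal C}|k|^{2p}|F_k(r,b')|^2+C_p\|\mu\|_\infty^2.\tag{5.1}$$
To obtain it, take a conic Fourier multiplier $\chi(D_\theta)$ supported in $\mathcal C$, and sum the conjugates of $\chi(D_\theta)^2$ by the reflections. By (ii), the sum is elliptic for a suitable $\chi$.

### 5.2. The kernel on a patch

Theorem 3 follows from the next statement, since the patches increase to a dense subset of $\Gamma$.

**Proposition 5.2.** *Let $\rho$ be continuous and real on $\Pi(b^0)$. Suppose that $F_k(b)=0$ for all admissible $(k,b)$ with $b_j>b_j^0$ for $j\ge2$. Then $\rho$ is a Killing displacement.*

Complex singularities of the resonance conditions were used in the plane in [PR] and [KS]. Analyticity is deduced from rational caustics, by other arguments, in [Hu] and [O]. In the planar case, the device in Step 5 below of differentiating the involution at a focal point appears in [Hu].

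*Proof. Step 1. Analyticity.* Taking $N$ proportional to $|k|$ in Lemma 5.1 shows that $F_k(r,b')$ decays exponentially in $\mathcal C$. So the analytic wave front set of the lift of $\mu$ avoids the interior of $\mathcal C$ [Hö, Sect. 8.4], and it is empty. Thus $\mu$ is analytic in the interior of $\Pi(b^0)$.

Assume that $\mu\ne0$, and expand it along $\gamma_0$ in the variables $x'=(x_3,\dots,x_n)$:
$$\mu=\sum_{|\alpha|=m}\mu_\alpha(\varphi)\,x'^{\alpha}+O(|x'|^{m+1}).$$
Write $s=s_1$. In Steps 2–5 we prove that
$$s\mu_\alpha\text{ is a trigonometric polynomial of degree}\le2-m,\tag{5.2}$$
which means that it vanishes if $m>2$.

*Step 2. Reduction to the ellipse.* For $k=(k_1,\alpha)$ set, on the edge,
$$\Psi_{\pm k}=\prod_{j\ge2}(a_{j+1}-s)^{\alpha_j/2}\exp\Big(\mp i\int\eta_k\Big).$$
As $\varrho\to0$, we have
$$\langle k,\theta\rangle\to\int\eta_k+\sum\alpha_j\psi_j,\qquad x_{j+1}\sim\text{const}\cdot\sqrt{a_{j+1}-s}\;\varrho_j\cos\psi_j.$$
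Among the monomials of degree $m$, only $x'^\alpha$ contains the mode $e^{i\sum\alpha_j\psi_j}$. Hence, with a nonzero constant,
$$F_k=\text{const}\cdot\varrho^\alpha\oint\mu_\alpha\Psi_k\,du+O(|\varrho|^{m+1}).$$

Suppose that $k$ is resonant at an edge point where $\partial_k^2h\neq0$ and $\partial_{b_1}\langle k,\omega\rangle\ne0$. By the implicit function theorem, this point is a limit of admissible points with all the $\varrho_j$ equal. Since $\mu$ is real, we obtain
$$\oint\mu_\alpha\Psi_k\,du=\oint\mu_\alpha\Psi_{-k}\,du=0.\tag{5.3}$$

Put $z=e^{i\varphi}$, so that
$$s=\tfrac12(a_1+a_2)-\tfrac14(a_2-a_1)(z^2+z^{-2}).$$
The zeros of $s$ are $\pm z_0^{\pm1}$, with $0<z_0<1$. Let $\mathcal S=[-z_0,z_0]$.

The form $du=\pm2\,d\varphi/\sqrt{s-b_1}$ is the holomorphic differential of the elliptic curve on which $\sqrt{s-b_1}$ is single-valued. By (4.2), at each point of this curve above $s=a_{j+1}$, the functions $\Psi_k$ and $\Psi_{-k}$ vanish to the orders $0$ and $\alpha_j$, in some order. They are therefore locally holomorphic and without common zeros, except for poles of order $m$ above $z=0,\infty$.

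*Step 3. Continuation to the slit sphere.* Let $\theta_b=\int\eta_{(1,0)}$, so that $\Psi_k=\Psi_{(0,\alpha)}e^{-ik_1\theta_b}$. Write $\theta_0$ for $\theta_b$ at $b_1=0$. It maps the complement of $\mathcal S\cup\mathcal S^{-1}$ conformally onto a cylinder $|\operatorname{Im}\theta_0|<\sigma_0$.

Suppose that $\mu_\alpha$ is holomorphic in $|\operatorname{Im}\theta_0|<\sigma$, where $0<\sigma<\sigma_0$. The function $\Phi(b_1)=\oint\mu_\alpha\Psi_k\,d\theta_b$ is holomorphic near $b_1=0$. Shifting the contour gives, for every $\sigma'<\sigma$ and for small $r$,
$$|\Phi(b_1)|\le C_{\sigma'}e^{-|k_1|(\sigma'-Cr)}\qquad(|b_1|\le r),$$
with $C$ independent of $\sigma'$ and $r$.

For large $|k_1|$ the vector $k$ lies in a fixed cone $\mathcal C$. By Lemma 4.2 and (5.3), $\Phi$ then has at least $c|k_1|\sqrt r$ zeros in $[r/4,r/2]$. Dividing by the corresponding Blaschke factors yields
$$|\Phi(0)|\le C_{\sigma'}e^{-|k_1|(\sigma'-Cr+c\sqrt r\log2)}.$$
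Choose $r$ small and then $\sigma'$ close to $\sigma$. It follows that $\mu_\alpha\Psi_{(0,\alpha)}$ extends to a wider cylinder. The same holds for $\mu_\alpha\Psi_{-(0,\alpha)}$, and hence for $\mu_\alpha$. Consequently $\mu_\alpha$ is holomorphic off $\mathcal S\cup\mathcal S^{-1}$.

*Step 4. Removal of the slit.* We have $\Psi_k(-z)=(-1)^{k_1}\Psi_k(z)$ on the unit circle. So we may treat the even and odd parts of $\mu_\alpha$ separately. Assume that $\mu_\alpha(-z)=(-1)^\kappa\mu_\alpha(z)$, and take a resonance from Lemma 4.3.

The part of the elliptic curve above $|z|\le1$ is an annulus containing two copies of $\mathcal S$. The form $\mu_\alpha\Psi_kdu$ is single-valued on it, and holomorphic off these copies. Its integrals over the two boundary circles are multiples of those in (5.3), so they vanish. The translation of the curve covering $z\mapsto-z$ preserves the form and exchanges the two copies. Hence the integral around each copy is zero:
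$$\oint_\gamma\mu_\alpha\Psi^{(l)}du=0.\tag{5.4}$$
Here $\gamma$ is a small loop around $\mathcal S$ on one sheet, and $\Psi^{(l)}$ is defined with $\eta^{(l)}$ in place of $\eta_k$, integrating from $z_0$.

The left side of (5.4) is analytic in $b_1$ across $a_1$, and its zeros accumulate at $a_1$. So (5.4) holds for all $b_1$ near $a_1$ and all $l\neq l_*$.

Near $\mathcal S$ use the coordinate $u$, in which $\mathcal S=[0,\ell]$ with $\ell=2\int_{-\infty}^0du$. By (4.3), $\Psi^{(l)}=\Psi^{(0)}e^{-2\pi ilu/\ell}$. Put $G=\mu_\alpha\Psi^{(0)}$. Choose $C=C(b_1)$ so that
$$G_1=G-Ce^{2\pi il_*u/\ell}\log\frac u{u-\ell}$$
satisfies $\oint_\gamma G_1e^{-2\pi ilu/\ell}du=0$ for *all* $l$. If there is no exceptional index, take $C=0$.

Expanding the cotangent in exponentials, we get
$$\oint_\gamma G_1(u)\cot\frac{\pi(u-u')}\ell\,du=0$$
for non-real $u'$, provided $\gamma$ lies in the strip $|\operatorname{Im}u|<|\operatorname{Im}u'|$. Let $u'$ be close to an interior point of $[0,\ell]$, and enlarge the loop across $u'$. Then $G_1(u')$ is expressed by an integral which is holomorphic in $u'$ across the real axis. Thus $G_1$ extends holomorphically across $(0,\ell)$.

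We claim that $C=0$. The jump of $\mu_\alpha$ across $\mathcal S$ is a constant multiple of $C/\Psi^{(l_*)}$, and it does not depend on $b_1$. If it is nonzero, then $\eta^{(l_*)}$ does not depend on $b_1$ either. But the rational function $(c_{l_*}+\tau)^2/Y^2$ has odd order at $s=b_1\neq a_1$, unless it vanishes identically. So $\eta^{(l_*)}=0$.

By (4.2) and (4.3) this forces $m=0$ and $\kappa=0$. Then the jump is a nonzero constant, whereas the jump of an even function across $\mathcal S$ is odd. This proves the claim.

Therefore $\mu_\alpha$ is holomorphic in the closed unit disc except at $\pm z_0$. Since $G$ is regular at $z=0$, $\mu_\alpha$ vanishes there to order at least $m$. Moreover (5.4) holds for all $l$.

*Step 5. The endpoints.* Now (5.4) says that $G(u)+G(u+\ell)$ has zero residue at $u=0$ against every power of the local coordinate $e^{-2\pi iu/\ell}-1$. So this sum is holomorphic at $u=0$.

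Near $z_0$ put $g=\mu_\alpha\prod(a_{j+1}-s)^{\alpha_j/2}$ and $\Theta(u)=\int_0^u\eta^{(0)}$. Then $G(u)=g(u)e^{-i\Theta(u)}$. The symmetry $z\mapsto-z$ acts by $u\mapsto\ell-u$, and produces the sign $(-1)^{\kappa+m}$. By (4.3) this sign cancels against $e^{-i\Theta(\ell)}$, and we get $G(u+\ell)=g(-u)e^{i\Theta(-u)}$.

Take $s$ as a local coordinate at $z_0$, in which $g$ does not depend on $b_1$. We conclude that
$$g(s)+g(\iota(s))\,e(s)\quad\text{is holomorphic at }s=0.\tag{5.5}$$
Here $\iota$ is the involution $u\mapsto-u$, and $e=e^{i(\Theta(u)+\Theta(-u))}=1+O(s^2)$. From $du=ds/Y$ we compute
$$\iota(s)=-s-\tfrac12\big(b_1^{-1}+a_1^{-1}+a_2^{-1}\big)s^2+O(s^3).$$
Thus $\partial_{b_1}\iota$ vanishes to order exactly two, and $\partial_{b_1}e=O(s^2)$.

Differentiate (5.5) with respect to $b_1$. We find that $s^2(g'+fg)$ is holomorphic at $0$, for some holomorphic function $f$. So $(ge^{\int f})'$ has at most a double pole, and $g$ has at most a simple pole. By parity the same is true at $-z_0$.

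Hence $s\mu_\alpha$ is holomorphic in the punctured disc and is $O(z^{m-2})$ at the origin. It is real on the unit circle, so reflection gives (5.2).

*Step 6. Induction on the order of vanishing.* Put $f=\mu\prod s_j$. By (5.2), the leading term of $f$ along $\gamma_0$ agrees with that of a polynomial in $x$ of degree at most two. We may subtract the polynomials in (4.1) from $f$, because Killing displacements satisfy the hypothesis.

For $m=0$ this leaves $\mu|_{\gamma_0}=c_1+c_2/s$. Since $F_0=0$ on the edge, this function has zero mean with respect to $d\varphi/\sqrt{s-b_1}$ for every $b_1\in(0,a_1)$. The mean of $1/s$ is less than $1/a_1$, and tends to $1/a_1$ as $b_1\uparrow a_1$. So $c_1=c_2=0$.

For $m=1$ the leading term is a combination of $x_i$, $x_1x_i$ and $x_2x_i$, $i\ge3$, and it can be subtracted entirely.

For $m=2$ we are left with $f=\sum c_jx_{j+1}^2+O(|x'|^3)$. Then $0=F_0=\sum c_jC_j\varrho_j^2+O(|\varrho|^3)$ with $C_j>0$, so all the $c_j$ vanish.

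For $m\ge3$ the leading term vanishes by (5.2). Thus, after subtraction of a Killing displacement, $\mu$ is flat at $\gamma_0$. By Step 1 it is zero. $\square$

## 6. From infinitesimal to global rigidity

No regular torus passes through the umbilics. We therefore work on one patch at a time, using only tori which project into that patch.

**Lemma 6.1.** *Let $X_t$ be a continuous family of convex domains satisfying (H), and suppose that $\Gamma_0$ contains a patch $\Pi=\Pi(b^0)$. Then $\Gamma_t$ contains a congruent copy of $\Pi$ for all small $t$.*

*Proof. Step 1. Normalization.* By the implicit function theorem, we may apply Euclidean motions depending continuously on $t$ so that the following holds for $t\le t_1$. The boundary $\Gamma_t$ contains the normal graph of a function $\rho_t$ over $\Pi$, with $\rho_0=0$, and $\rho_t$ is orthogonal in $L^2(\Pi)$ to the Killing displacements. Suppose that $\rho_t$ is not identically zero on $[0,t_1]$.

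The family $\rho_t$ is bounded in $C^\infty(\Pi)$. By interpolation, $\|\rho_t\|_{C^p}\le C_{p,\eta}\|\rho_t\|_\infty^{1-\eta}$ for all $p$ and all $\eta\in(0,1)$. A diagonal argument gives $K=\lambda^{o(1)}\to\infty$ such that, for each $p$ and all large $\lambda$,
$$\|\rho_t\|_{C^p}\le K\max(\|\rho_t\|_\infty,\lambda^{-1}),\qquad t\le t_1.$$
Choose $K_1=\lambda^{o(1)}$ with $K_1/K^p\to\infty$ for every $p$. Put $\varepsilon=K_1/\lambda$, and let $T$ be the first time at which $\|\rho_t\|_\infty=\varepsilon$. Then the bounds on $\rho_t$ required in Proposition 3.1 hold on $[0,T]$. The function $\rho^\lambda=\rho_T/\varepsilon$ satisfies
$$\|\rho^\lambda\|_\infty=1,\qquad\|\rho^\lambda\|_{C^p}\le K.$$

*Step 2. The resonant coefficients.* Take $\mathcal C$ and $r$ from Lemma 5.1 for $b'=b^0$. We claim that
$$|\mathcal R_k\rho^\lambda(b)|\le C/K_1\tag{6.1}$$
in each of the following cases:

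1. uniformly for $k\in\mathcal C$ with $0<|k|\le K$, and resonant $b=(b_1,b^0)$ with $b_1\in[r,2r]$;
2. for each fixed admissible pair $(k,b)$ with $b_j>b_j^0$ for $j\ge2$.

Put $\delta=K_1^{-2}$, and suppose first that $k\ne0$. By Lemmas 4.1 and 4.2, the resonant hyperplane contains a ball of frequencies of radius $c\delta$ whose tori are within $O(\delta)$ of $b$ and satisfy $b_j\ge b_j^0+\delta$. Lemma 3.2 gives a torus in this ball satisfying (a)–(c). For every $k$ it also gives a torus satisfying (a) and (b), with $L=\{0\}$, at distance $O(\delta)$ from $b$.

The $b$-derivatives of $\mathcal R_k\rho^\lambda$ and $\mathcal R_0\rho^\lambda$ are $O(K)$. So (3.1) bounds the left side of (6.1) by $C/(\lambda\varepsilon)+C\delta K$. This proves the claim.

*Step 3. Compactness.* Let $\mu^\lambda$ correspond to $\rho^\lambda$, and fix $p$. For large $k\in\mathcal C$ with $|k|\le K$, apply Lemma 5.1(i) with $N=\lceil p\log|k|\rceil$. By (6.1),
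$$|F_k(r,b^0)|\le C|k|^{-p}+CK^{Cp}/K_1\le C_p|k|^{-p}.$$
For $|k|>K$ the same bound follows from $\|\rho^\lambda\|_{C^{p+1}}\le K$.

By (5.1), the functions $\mu^\lambda$ are bounded in every Sobolev space on $\Lambda_{(r,b^0)}$. This torus projects onto $\Pi$. Hence a subsequence of $\rho^\lambda$ converges uniformly on $\Pi$ to a function $\rho$ with $\|\rho\|_\infty=1$.

The limit $\rho$ is orthogonal to the Killing displacements. By the second case of (6.1) and Proposition 5.2, it is itself a Killing displacement. This is a contradiction. $\square$

*Proof of Theorem 1.* Let $t_0$ be the supremum of those $t$ for which all $X_{t'}$, $t'\le t$, are congruent to $\mathcal E$. Then $X_{t_0}$ is congruent to $\mathcal E$. Suppose that $t_0<1$, and choose $t_1>t_0$ so that $X_t$ is convex for $t\in[t_0,t_1]$.

Fix a patch $\Pi$. The set of $t\in[t_0,t_1]$ for which $\Gamma_t$ contains a congruent copy of $\Pi$ is closed and contains $t_0$. By Lemma 6.1, it contains a right neighbourhood of each of its points. So it is all of $[t_0,t_1]$.

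The interval $[t_0,t_1]$ does not depend on $\Pi$. Let the patches increase to a dense subset of $\Gamma$, and pass to a convergent subsequence of the motions. For each $t\in[t_0,t_1]$ we find that $\Gamma_t$ contains a congruent copy of $\Gamma$. Since $X_t$ is convex, $\Gamma_t$ coincides with that copy. This contradicts the definition of $t_0$. $\square$
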